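\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\iu}{\mathrm{i}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\begin{document}

\title{Generic Nondegeneracy of Relative Equilibria of Point Vortices}
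\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every relative equilibrium of $N$ point vortices in the plane is nondegenerate, for any $N$ and all vortex strengths outside an algebraic hypersurface. This answers the point vortex version of a question of Smale. The exact number of complex relative equilibria is also determined: For $N=2,\ldots,7$ it is $1$, $5$, $56$, $1104$, $33384$ and $1427880$. The proof combines bifurcation from a vortex of zero strength with the dynamics of a rational map attached to the configuration.
\end{abstract}

\maketitle

\section{Introduction}

A relative equilibrium of the planar $N$-vortex problem is a configuration of point vortices that moves as a rigid body. Such configurations have been studied since the nineteenth century, and we refer to \cite{Aref} for a survey. Those that rotate are the critical points of the Hamiltonian at fixed angular impulse, and one calls them nondegenerate if they are nondegenerate critical points once the rotations have been factored out.

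Much of the theory takes nondegeneracy as a hypothesis. It is needed in order to count relative equilibria by Morse theory \cites{Palmore,Roberts}, and conditions of this kind allow one to replace the point vortices by vortex patches \cite{HW} or hollow vortices \cite{CWW}. It does not always hold: Four equal vortices at the vertices and the center of an equilateral triangle are degenerate \cite{MS}. For the Newtonian $N$-body problem, Smale asked whether all relative equilibria are nondegenerate for almost every choice of masses \cite{Smale}, and Moeckel showed that they are when $N=4$ \cite{Moeckel}. The same question arises for vortices. Sard's theorem does not answer it, because $N$ strengths are too few to perturb $2N-3$ equations independently.

A related problem is to count the solutions. For generic admissible strengths, O'Neil found that there are $(N-2)!$ stationary and $(N-1)!$ translating configurations \cite{ONeil87}. These are governed by holomorphic equations, whereas the rotating ones are not, and much less is known about them. For four vortices there are finiteness theorems and upper bounds \cites{ONeil07,HM,Yu}, including O'Neil's bound of $56$. Finiteness for five vortices is studied in \cite{YZ}, following the work of Albouy and Kaloshin on five bodies \cite{AK}. Finiteness does not, however, imply nondegeneracy. We know of no proof of generic nondegeneracy, and of no exact count, for any $N\geq5$.

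Our approach shares two ideas with Varholm's construction of solitary water waves with point vortices \cite{Varholm}. The first is to use a vortex strength as a bifurcation parameter, since the linearized equations become block triangular where it vanishes. The second is that a matrix which depends analytically on parameters is generically invertible as soon as it is invertible in a single degenerate limit. In \cite{Varholm} the matrix is explicit. Here it is the Hessian at an unknown solution, so every branch of solutions has to be followed to the limit, including the complex ones.

In this paper we carry this out for all $N$. We show that, for strengths outside an algebraic hypersurface, all complex relative equilibria are nondegenerate, and we give a recursion for their number (Theorem~\ref{thm:main}). In particular, the reduced Hamiltonian is a Morse function for almost all positive strengths (Corollary~\ref{cor:real}). There are two obstacles. One is that a vortex of vanishing strength need not become negligible: It can escape to infinity while holding another vortex in place, or it can pull the configuration apart. This leads to two auxiliary problems. The other is that nondegeneracy alone does not pass from $N$ to $N+1$ vortices. We therefore prove a stronger statement, concerning the multipliers and critical orbits of a rational map.

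Several of the tools have been used before. Xia added small masses one at a time to count real central configurations for certain open sets of masses \cite{Xia}. Independent coordinates $z$ and $w$, and the summation of the equations over clusters, appear in \cite{AK}, and Jensen and Leykin take the masses to be Puiseux series \cite{JL}. The equation for a vortex of zero strength is the gravitational lens equation, which was studied through complex dynamics in \cite{KN}, and under the addition of weak poles in \cite{SLL}. For the reduction of rational maps, see \cite{Benedetto}. No result from these works is used in the proofs.

Section~\ref{sec:formulation} formulates the problem and the inductive statement, and Section~\ref{sec:setting} provides the algebraic setting. In Section~\ref{sec:bifurcation} we find all solutions with one small parameter, and in Section~\ref{sec:map} we study their rational maps. The induction is completed in Section~\ref{sec:main}. The case of two vortices, where it starts, is treated in Appendix~\ref{app:two}.

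\section{Formulation}\label{sec:formulation}

\subsection{Relative equilibria}
Point vortices at $q_1,\ldots,q_N\in\C$, with nonzero real strengths $\gamma_1,\ldots,\gamma_N$, move according to
\begin{equation}\label{eq:motion}
    \dot q_i^{\,*}=\frac{1}{2\pi\iu}\sum_{k\neq i}\frac{\gamma_k}{q_i-q_k},
\end{equation}
where the star denotes complex conjugation. They rotate about the origin with angular velocity $\Omega\neq0$ precisely when $z=q$ and $w=2\pi\Omega q^*$ satisfy
\begin{equation}\label{eq:free}
    w_i=\sum_{k\neq i}\frac{\gamma_k}{z_{ik}},\qquad z_i=\sum_{k\neq i}\frac{\gamma_k}{w_{ik}}
\end{equation}
for all $i$, where $z_{ik}\coloneqq z_i-z_k$ and $w_{ik}\coloneqq w_i-w_k$.

From now on $z$ and $w$ are independent, and the vortices are indexed by a finite set $J$ with $\abs J\geq2$. We call \eqref{eq:free} the \emph{free problem} on $J$. Its solutions are the critical points of
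\[
    H_J\coloneqq\sum_{\{i,k\}\subseteq J}\gamma_i\gamma_k\log(z_{ik}w_{ik})-\sum_{i\in J}\gamma_iz_iw_i .
\]
Only derivatives of the logarithms will be used, so this makes sense over any field of characteristic zero. For a set $B$ of indices we write
\[
    \gamma_B\coloneqq\sum_{i\in B}\gamma_i,\qquad L_B\coloneqq\sum_{\{i,k\}\subseteq B}\gamma_i\gamma_k .
\]

\subsection{Pinned and anchored problems}
Let $P$ and $M$ be disjoint finite sets, let $j\in P$, and let $b$ be a parameter. The vortices in $P$ are \emph{full}. Those in $M$ are \emph{half vortices}, and have a $z$-coordinate only. Define
\begin{equation}\label{eq:general}
\begin{aligned}
    H\coloneqq{}&\sum_{\{i,k\}\subseteq P\cup M}\gamma_i\gamma_k\log z_{ik}+\sum_{\{i,k\}\subseteq P}\gamma_i\gamma_k\log w_{ik}-\sum_{i\in P}\gamma_iz_iw_i\\
    &+(b+\gamma_M)\sum_{i\in P}\gamma_i\log w_i-(b\gamma_P-L_M)\log w_j .
\end{aligned}
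\end{equation}
We need the critical points of $H$ in three cases:
\begin{itemize}
    \item If $b=0$ and $M=\emptyset$, we have the free problem on $P$.
    \item If $b=0$ and $M=\{l\}$, then $H$ is the restriction of $H_J$ to $w_l=0$, where $J=P\cup\{l\}$. This is the problem on $J$ \emph{pinned} at $l$. It has no solutions if $\abs J=2$, since $\partial H/\partial z_l$ then never vanishes.
    \item If $b\neq0$ and $\abs P\geq2$, we have the \emph{anchored} problem $(P,M,j,b)$.
\end{itemize}
The \emph{mirror image} of a problem is obtained by exchanging $z$ and $w$. A problem is \emph{generic} if the strengths, together with $b$ in the anchored case, are algebraically independent over $\Q$. Its solutions are taken in an algebraically closed field containing these parameters.

The function $H$ is invariant under the scaling $(z,w)\mapsto(\lambda z,w/\lambda)$, and solutions will always be counted modulo this scaling. A solution is \emph{nondegenerate} if the kernel of the Hessian is the line tangent to its scaling orbit. Equivalently, it is a nondegenerate critical point on a slice such as $z_{ik}=1$. Translating and dilating $z$ shows that every solution satisfies
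\begin{equation}\label{eq:identities}
    \sum_{i\in P}\gamma_iw_i=0,\qquad\sum_{i\in P}\gamma_iz_iw_i=L_{P\cup M}.
\end{equation}
In the free problem we also have $\sum\gamma_iz_i=0$, by symmetry.

\subsection{The vortex map}
To a solution of a generic problem we attach the rational functions
\[
    \rho(z)\coloneqq\sum_{i\in P\cup M}\frac{\gamma_i}{z-z_i},\qquad
    \sigma(w)\coloneqq\sum_{i\in P}\frac{\gamma_i}{w-w_i}+\frac{b+\gamma_M}{w}.
\]
We view $\rho$ as a map from a $z$-sphere $\PP^1_z$ to a $w$-sphere $\PP^1_w$, and $\sigma$ as a map in the opposite direction. Together they form a self-map $f$ of the disjoint union of the two spheres, which we call the \emph{vortex map}. A \emph{cycle} is a pair $(z,w)$ with $\rho(z)=w$ and $\sigma(w)=z$, and its \emph{multiplier} is the derivative of $\sigma\circ\rho$ at the fixed point $z$. In the free problem, the finite cycles are the equilibrium positions for an additional vortex of zero strength.

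Denote the two origins by $0_z=\sigma(\infty)$ and $0_w=\rho(\infty)$. In the pinned and anchored problems, $(\infty,0)$ is a cycle. The \emph{special points} of $f$ are its critical points, the point $0_z$ and, in the free problem, also $0_w$. Neither the poles nor $\infty$ are critical, because the poles are simple and the sum of the residues is nonzero. We say that a point is \emph{wandering} if its forward orbit, the point itself included, is infinite and contains neither $0_z$ nor $0_w$.

\begin{definition}[Tame solutions]
A solution of a generic problem is \emph{tame} if
\begin{enumerate}[(T1)]
    \item it is nondegenerate,
    \item the multiplier of every cycle is transcendental over $\Q$, and
    \item the image under $f$ of every special point is wandering.
\end{enumerate}
The problem is tame if all its solutions are.
\end{definition}

A tame problem has finitely many solutions on a slice, and they are algebraic over the parameters. Consequently, neither tameness nor the number of solutions depends on the choice of field. We write $\cO(f)$ for the set of points $f^k(p)$ with $p$ special and $k\geq1$.

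\begin{lemma}[Consequences of tameness]\label{lem:tame}
For a tame solution, the following hold.
\begin{enumerate}[(i)]
    \item The points of $\cO(f)$ are finite and nonzero. Neither they nor the special points are zeros of $f$, poles of $f$, or points of a cycle.
    \item If $\rho$ or $\sigma$ has $d$ poles, then it has $d-1$ finite zeros, all simple.
    \item In the free problem with $m$ vortices, all $z_i$ and $w_i$ are nonzero. There are exactly $m^2+1$ cycles, and their coordinates are finite and nonzero.
\end{enumerate}
Moreover, if the free problem on $J$ is tame, then
\begin{equation}\label{eq:force}
    h\coloneqq\frac{\partial H_J}{\partial w_l}\neq0
\end{equation}
at every solution of the problem on $J$ pinned at $l$.
\end{lemma}
\begin{proof}
The map $f$ sends poles to $\infty$, and sends $\infty$ and the other zeros to an origin. Hence (i) follows from (T3), and (ii) follows because no zero is critical. In the free problem both origins are special, so they are neither poles nor points of a cycle. Then $\infty$ is not on a cycle either. The $m^2+1$ fixed points of $\sigma\circ\rho$ are simple by (T2). Finally, a pinned solution with $h=0$ would be a free solution with $w_l=0$.
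\end{proof}

\section{Algebraic setting}\label{sec:setting}

Single out one parameter of a generic problem, and call it $t$. Let $\F$ be the algebraic closure of the field generated over $\Q$ by the other parameters, and let $K$ be the field of Puiseux series in $t$ over $\F$. Since $K$ is algebraically closed, it suffices to study solutions over $K$.

We write $v(u)$ for the lowest exponent of $u\in K$, and set $\abs u\coloneqq e^{-v(u)}$. This absolute value is ultrametric. The notation $u=O(u')$, $u=o(u')$ and $u\asymp u'$ means $\abs u\leq\abs{u'}$, $\abs u<\abs{u'}$ and $\abs u=\abs{u'}$, respectively, and $u$ is a \emph{unit} if $u\asymp1$. The \emph{residue} $\bar u\in\PP^1(\F)$ is the constant term of $u$ if $u=O(1)$, and is $\infty$ otherwise. We also say that $u$ \emph{reduces} to $\bar u$. An element of $K$ is transcendental over $\Q$ if $\abs u>1$, or if its residue is transcendental.

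The implicit function theorem will be used in the following form, always on a slice.

\begin{lemma}[Bifurcation]\label{lem:ift}
Suppose that the derivatives of $H(X,Y,t)$ with respect to $X$ and $Y$ are rational over $\F$ and regular at $(\bar X,\bar Y,0)$. Suppose also that, up to a term depending only on $t$,
\[
    H=H^0(X)+tH^1(X,Y)+O(t^2)
\]
near this point. If $H$ has a critical point over $K$ with residue $(\bar X,\bar Y)$, then $\bar X$ is critical for $H^0$ and $\bar Y$ is critical for $H^1(\bar X,\cdot)$. Conversely, if these are nondegenerate critical points, then $H$ has exactly one critical point with residue $(\bar X,\bar Y)$, and it is nondegenerate.
\end{lemma}
\begin{proof}
The system $(\partial_XH,t^{-1}\partial_YH)=0$ is regular at $t=0$. Its Jacobian there is block triangular, with the two Hessians on the diagonal. If they are invertible, the formal implicit function theorem gives a solution in $\F[[t]]$. The difference of two solutions with the same residue is annihilated by a matrix whose residue is this Jacobian, and so it vanishes.
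\end{proof}

The next two lemmas limit how a solution can degenerate. Write \eqref{eq:general} as $H=\sum_\alpha c_\alpha\log\ell_\alpha-\sum_P\gamma_iz_iw_i$, where the $\ell_\alpha$ are the linear forms that appear, and note that $\bar c_\alpha$ is the value of $c_\alpha$ at $t=0$.

\begin{lemma}[Variation of the parameters]\label{lem:variation}
Consider a solution over $K$.
\begin{enumerate}[(i)]
    \item If $t$ is not the strength of a full vortex, then $\sum_\alpha\bar c_\alpha v(\ell_\alpha)=0$.
    \item If the problem is free and $t=\gamma_n$, then $z_iw_i=O(1)$ for $i\neq n$, and $tz_nw_n=-\sum_\alpha\bar c_\alpha v(\ell_\alpha)+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta$ be a derivation of $K$. Pairing the vanishing gradient of $H$ with $(\delta z,\delta w)$, and then using \eqref{eq:identities}, we obtain
\[
    \sum_\alpha c_\alpha\frac{\delta\ell_\alpha}{\ell_\alpha}=\sum_{i\in P}\gamma_i\,\delta(z_iw_i)=\delta L_{P\cup M}-\sum_{i\in P}z_iw_i\,\delta\gamma_i .
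\]
If $\delta=t\,d/dt$, then $\delta u/u=v(u)+o(1)$ for all $u\neq0$, and $\delta L_{P\cup M}=o(1)$. This gives (i) and the last part of (ii). For $i\neq n$ we extend $\partial/\partial\gamma_i$ to $\F$, and let it act on the coefficients of a series. Then $\delta u/u=O(1)$, which gives the first part of (ii).
\end{proof}

\begin{lemma}[Triangles]\label{lem:triangle}
If $z_{ik}w_{ik}$ is a unit for all distinct $i,k\in J$, then all the $z_{ik}$ have the same absolute value, and so do all the $w_{ik}$.
\end{lemma}
\begin{proof}
If $\abs{z_{ik}}<\abs{z_{il}}$, then $\abs{w_{ik}}>\abs{w_{il}}$, whence $\abs{z_{kl}w_{kl}}=\abs{z_{il}w_{ik}}>1$. Thus any two pairs with an index in common have the same $\abs{z_{ik}}$.
\end{proof}

Finally, we need to reduce rational maps. A function $\varphi_0(u)=\sum r_i/(u-p_i)$ has \emph{good reduction} if the $r_i$ are units and the $p_i$ have distinct finite residues. We then put $\bar\varphi(u)\coloneqq\sum\bar r_i/(u-\bar p_i)$. In the next lemma, derivatives are computed in the charts $u$ or $1/u$, chosen so that the point and its image are $O(1)$. The multiplier of a cycle is a product of two such derivatives.

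\begin{lemma}[A weak pole]\label{lem:hole}
Let $\varphi_0$ have good reduction, and let $\varphi=\varphi_0+t/(u-x)$, where $x\in K$ is not a pole of $\varphi_0$. We call $\bar x$ the \emph{hole} of $\varphi$.
\begin{enumerate}[(i)]
    \item If $\bar u\neq\bar x$, then the value and the derivative of $\varphi$ at $u$ reduce to those of $\bar\varphi$ at $\bar u$. For $\varphi_0$ this holds at every point.
    \item If $\varphi$ \emph{jumps} at $u$, meaning that $\varphi(u)$ does not reduce to $\bar\varphi(\bar u)$, then its derivative at $u$ has absolute value greater than $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\bar\varphi=R_0/S_0$ with coprime homogeneous forms. Then $\varphi=R/S$, where $R$ and $S$ are coprime forms that reduce to $\ell R_0$ and $\ell S_0$, and $\ell$ is a nonzero linear form vanishing at $\bar x$. This proves (i). In (ii) we must have $\bar u=\bar x$. With $c=\varphi(u)$, the derivative in the chosen charts is $(R'(u)-cS'(u))/S(u)$. The denominator is $o(1)$, while the numerator reduces to $\ell'(\bar u)(R_0-\bar cS_0)(\bar u)\neq0$.
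\end{proof}

\section{Local bifurcation}\label{sec:bifurcation}

We now describe all solutions over $K$ in terms of solutions of smaller problems over $\F$. Each description is valid after a suitable scaling. We denote by $\rho_0$ and $\sigma_0$ the functions $\rho$ and $\sigma$ with the weak poles, of residue $t$, left out. Their reductions are $\bar\rho$ and $\bar\sigma$.

\begin{proposition}[A weak half vortex]\label{prop:half}
Consider a generic anchored problem $(P,M,j,b)$ with $t=\gamma_\mu$ for some $\mu\in M$. Put $M'=M\setminus\{\mu\}$ and $x=z_\mu$, and suppose that $(P,M',j,b)$ is tame. Then reduction is a bijection from the solutions onto the pairs consisting of a solution of $(P,M',j,b)$ and a finite zero $\bar x$ of its $\bar\rho$. All solutions are nondegenerate.
\end{proposition}
\begin{proof}
Scale so that $w_j=1$. Part (i) of Lemma~\ref{lem:variation} is a linear relation, with rational coefficients, between monomials in the remaining parameters. The coefficient of $b\gamma_i$ shows that $w_i$ is a unit for every $i\in P$. The other coefficients then show that $z_{ik}w_{ik}$ is a unit for $i,k\in P$, and that $z_{ik}$ is a unit for $i\in P\cup M'$ and $k\in M'$. By \eqref{eq:identities}, the $w_{ik}$ cannot all be $o(1)$. Lemma~\ref{lem:triangle} thus implies that $w_{ik}$ and $z_{ik}$ are units for $i,k\in P$. The equation $\partial H/\partial w_j=0$ gives $z_j=O(1)$, so $\rho_0$ has good reduction.

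The equation for $x$ is $\rho_0(x)=0$. The numerator of $\rho_0$ has the unit $\gamma_{P\cup M'}$ as its leading coefficient, so $\bar x$ is a finite zero of $\bar\rho$. Now apply Lemma~\ref{lem:ift} with $Y=x$. Here $H^0$ is the function of the smaller problem and $\partial_xH^1=\bar\rho(x)$, whose zeros are simple by Lemma~\ref{lem:tame}.
\end{proof}

\begin{proposition}[A weak pole at the origin]\label{prop:origin}
Suppose that the generic free and pinned problems on $J$ are tame.
\begin{enumerate}[(i)]
    \item For the anchored problem $(J,\emptyset,j,b)$ with $t=b$, reduction is a bijection from the solutions onto the union of the free solutions on $J$ and the solutions on $J$ pinned at some $l\in J$.
    \item For the problem on $J\cup\{\mu\}$ pinned at $\mu$, with $t=\gamma_\mu$ and $x=z_\mu$, it is a bijection onto the pairs consisting of an element of this union and a finite zero $\bar x$ of its $\bar\rho$.
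\end{enumerate}
All solutions are nondegenerate, and $w_l\asymp t$ when the limit is pinned at $l$.
\end{proposition}
\begin{proof}
In both cases
\[
    H=H_J+t\sum_{i\in J}c_i\log w_i+\Bigl[t\sum_{i\in J}\gamma_i\log(z_i-x)\Bigr],
\]
where the bracket is present only in (ii). Here $c_i=\gamma_i$, except that $c_j=\gamma_j-\gamma_J$ in (i), so every $c_i$ is nonzero. By Lemmas~\ref{lem:variation} and~\ref{lem:triangle} we may scale so that $z_{ik}$ and $w_{ik}$ are units for $i,k\in J$. Then \eqref{eq:identities} gives $w_i=O(1)$, and at most one $w_i$ is $o(1)$. The equation $\partial H/\partial w_i=0$, for an index such that $w_i$ is a unit, shows that $z_i=O(1)$. Hence this holds for all $i\in J$. In (ii), the residue $\bar x$ is a finite zero of $\bar\rho$, as in the previous proof.

If all $w_i$ are units, then Lemma~\ref{lem:ift} applies with $H^0=H_J$. If $w_l=o(1)$, then all equations except $\partial H/\partial w_l=0$ reduce to those of the problem pinned at $l$, together with $\bar\rho(\bar x)=0$ in (ii). The remaining equation and \eqref{eq:force} show that $u\coloneqq w_l/t$ is a unit. We apply Lemma~\ref{lem:ift} with $H^0=H_J|_{w_l=0}$ and
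\[
    H^1=hu+c_l\log u+\Bigl[\sum_{i\in J}\gamma_i\log(z_i-x)\Bigr]+\cdots.
\]
Here and below, the dots stand for terms that are independent of $Y$, which in this case is $u$ or $(u,x)$. The only critical value of the variable $u$ is $-c_l/h$, and it is nondegenerate.
\end{proof}

For the free problem there are three possibilities.

\begin{proposition}[A weak vortex]\label{prop:weak}
Consider the generic free problem on $J\cup\{n\}$, where $\abs J\geq2$, and put $t=\gamma_n$ and $(x,y)=(z_n,w_n)$. Suppose that the generic free and pinned problems on $J$ are tame, as well as all generic anchored problems with fewer than $\abs J$ full vortices. Then every solution is of exactly one of the following types.
\begin{enumerate}[(i)]
    \item \emph{Regular:} The vortices in $J$ reduce to a free solution, and $(\bar x,\bar y)$ is one of its cycles.
    \item \emph{Pinning:} The vortices in $J$ reduce to a solution pinned at some $l$, and
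    \begin{equation}\label{eq:pinning}
        \overline{tx}=h,\qquad\overline{y/t}=\frac{\gamma_J}{h},\qquad\overline{w_l/t}=\frac{\gamma_J-\gamma_l}{h};
    \end{equation}
    or the mirror image of this holds.
    \item \emph{Splitting:} There is a partition $J=P\cup Q\cup M$ with $\abs P,\abs Q\geq2$, and there are $j\in P$ and $l\in Q$, such that $x-z_j\asymp t$ and $y-w_l\asymp1$. The coordinates $(z_i)_{i\in P}$ and $(w_i)_{i\in P\cup M}$ reduce to a solution of the mirror image of $(P,M,j,\gamma_Q)$. The coordinates $(z_i/t)_{i\in Q\cup M}$ and $(tw_i)_{i\in Q}$ reduce to a solution of $(Q,M,l,\gamma_P)$.
\end{enumerate}
Each choice of limiting data, with the limiting solutions taken modulo scaling, belongs to exactly one solution. All solutions are nondegenerate.
\end{proposition}
\begin{proof}
The equations for the weak vortex are $y=\rho_0(x)$ and $x=\sigma_0(y)$. By Lemma~\ref{lem:variation}, we have $z_iw_i=O(1)$ for $i\in J$, and
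\[
    txy=c+o(1),\qquad c\coloneqq-\sum_{\{i,k\}\subseteq J}\gamma_i\gamma_k\,v(z_{ik}w_{ik}).
\]

\emph{The case $c=0$.} The products $\gamma_i\gamma_k$ are linearly independent over $\Q$, so Lemma~\ref{lem:triangle} lets us assume that $z_{ik}$ and $w_{ik}$ are units for $i,k\in J$. At most one $z_i$ satisfies $z_i-x=o(1)$, and \eqref{eq:free} for any other index gives $w_i=O(1)$. It follows that all $w_i$, and likewise all $z_i$, are $O(1)$ for $i\in J$. Thus $\rho_0$ and $\sigma_0$ have good reduction, and $\bar y=\bar\rho(\bar x)$ and $\bar x=\bar\sigma(\bar y)$.

If $\bar x$ and $\bar y$ are finite, then they are not poles. We apply Lemma~\ref{lem:ift} with $H^0=H_J$ and
\[
    H^1=\sum_{i\in J}\gamma_i\log\bigl((x-z_i)(y-w_i)\bigr)-xy .
\]
The critical points of $H^1$ in $Y=(x,y)$ are the cycles, and the Hessian determinant is $\bar\rho'\bar\sigma'-1$. This is nonzero by (T2), and we obtain type (i).

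Otherwise we may assume that $\bar x=\infty$, after passing to the mirror image if necessary. Then $\bar y=0$ is a pole of $\bar\sigma$, so $\bar w_l=0$ for some $l$. The weak vortex contributes $o(1)$ to all the equations for $J$ except $\partial H/\partial w_l=0$, and the limit is therefore pinned at $l$. The exceptional equation and \eqref{eq:force} give $y-w_l\asymp t$. Hence $x=\sigma_0(y)\asymp1/t$ and $y=\rho_0(x)\asymp t$. In the variables $Y=(\xi,\eta,u)=(tx,y/t,w_l/t)$ we have $H^0=H_J|_{w_l=0}$ and
\[
    H^1=hu+\gamma_J\log\xi+\gamma_l\log(\eta-u)-\xi\eta+\cdots.
\]
The only critical point is \eqref{eq:pinning}, and the Hessian determinant there is $\gamma_l/(\eta-u)^2\neq0$. This is type (ii).

\emph{The case $c\neq0$.} Let $B\subseteq J\cup\{n\}$ be the set of vortices whose $z$-coordinate lies in an open or closed ball with center $\zeta$. Since $\abs{z_i-\zeta}<\abs{z_{ik}}$ for $i\in B$ and $k\notin B$, the equations \eqref{eq:free} give
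\begin{equation}\label{eq:cluster}
    \sum_{i\in B}\gamma_i(z_i-\zeta)w_i=L_B+\sum_{i\in B,\,k\notin B}\gamma_i\gamma_k\frac{z_i-\zeta}{z_{ik}}=L_{B\cap J}+o(1).
\end{equation}
The same holds with $z$ and $w$ exchanged. Note that $L_{B\cap J}$ is a unit unless $\abs{B\cap J}\leq1$. Take the open ball with center $z_i\neq0$ and radius $\abs{z_i}$. The left-hand side of \eqref{eq:cluster} is then $o(1)$, because $\gamma_kz_kw_k=O(1)$ for all $k$, including $k=n$. We conclude that
\begin{equation}\label{eq:separation}
    \abs{z_{ik}}=\max(\abs{z_i},\abs{z_k}),\qquad\abs{w_{ik}}=\max(\abs{w_i},\abs{w_k})
\end{equation}
for all distinct $i,k\in J$.

Since $xy=x\rho_0(x)\asymp1/t$, there is some $j\in J$ with $x-z_j=o(x)$. Similarly, there is some $l\in J$ with $y-w_l=o(y)$. Scale so that $z_j=1$, whence $y\asymp w_l\asymp1/t$. Let $R\geq1$ be the largest $\abs{z_i}$ for $i\in J$, and put
\[
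    P\coloneqq\{i\in J:\abs{z_i}=R\},\qquad P'\coloneqq\{i\in J:\abs{w_i}\leq1/R\}.
\]
Then $P\subseteq P'$ and $l\notin P'$. We apply \eqref{eq:cluster} to the ball $\abs w\leq1/R$, in which the vortices outside $P$ contribute $o(1)$, and to the balls $\abs z\leq R$ and $\abs z<R$. This yields
\[
    \sum_{i\in P}\gamma_iz_iw_i=L_{P'}+o(1),\qquad\sum_{\abs{z_i}=R}\gamma_iz_iw_i=L_J-L_{J\setminus P}+o(1),
\]
where the second sum includes $i=n$ if and only if $R=1$. If $R>1$, then $L_J=L_{J\setminus P}+L_{P'}$. This is false, as the monomials $\gamma_i\gamma_l$ with $i\in P$ appear only on the left. Hence $R=1$, and $c=L_J-L_{J\setminus P}-L_{P'}$.

By symmetry, the largest $\abs{w_i}$ is $1/\abs t$. If $Q\subseteq J$ is the set where it is attained, and $Q'\coloneqq\{i\in J:z_i=O(t)\}\supseteq Q$, then also $c=L_J-L_{J\setminus Q}-L_{Q'}$. For $i\in J\setminus P$ with $i\neq l$, the coefficient of $\gamma_i\gamma_l$ vanishes in the first expression for $c$, and so $i\in Q'$ by the second. Thus $Q'=J\setminus P$, and likewise $P'=J\setminus Q$. With $M\coloneqq J\setminus(P\cup Q)$ we find
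\[
    c=\gamma_P\gamma_Q-L_M .
\]

The identities $\sum\gamma_iz_i=\sum\gamma_iw_i=0$ force $\abs P,\abs Q\geq2$. The $z_i$ with $i\in P$ have distinct residues by \eqref{eq:separation}. So do the $w_i$ with $i\in P\cup M$, because \eqref{eq:cluster} shows that the ball $\abs w<1$ contains at most one of them. The same is true of $z_i'\coloneqq z_i/t$ for $i\in Q\cup M$, and of $w_i'\coloneqq tw_i$ for $i\in Q$. The equations for the weak vortex now show that $\xi\coloneqq(x-z_j)/t$ and $\eta\coloneqq y-w_l$ are units.

Let $X$ consist of these four groups of coordinates, and let $Y=(\xi,\eta)$. Using $txy=(z_j+t\xi)(w_l'+t\eta)$, we compute
\begin{align*}
    H^0&=U(z,w)+V(z',w')+c\log(z_jw_l')-z_jw_l',\\
    H^1&=\gamma_j\log\xi+\gamma_l\log\eta-\xi w_l'-\eta z_j+\cdots,
\end{align*}
where $U$ and $V$ are the functions of the two anchored problems in (iii). Each of them is invariant under its own scaling. On the slice $z_j=1$, the function $H^0$ therefore separates into $U$ on a slice, $V$ on a slice, and $c\log s-s$ with $s=w_l'$. Its critical points are given by a solution of each anchored problem together with $s=c$, and they are nondegenerate. The function $H^1$ has exactly one critical point, which is also nondegenerate. Lemma~\ref{lem:ift} completes the proof.
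\end{proof}

\begin{remark}
The smallest problem with a pinning solution has four vortices. Splitting solutions first appear for five vortices, and those with $M\neq\emptyset$ for six. None of these solutions is of the physical form $w=2\pi\Omega z^*$ for small $t$. They must still be treated, because a physical branch may become complex when it is continued towards $t=0$.
\end{remark}

\section{Properties of the vortex map}\label{sec:map}

It remains to verify (T2) and (T3) for the solutions that we have found. We begin with the local picture near a weak vortex.

\begin{lemma}[Weak poles on a cycle]\label{lem:local}
Let $\rho=\rho_0+t/(z-x)$ and $\sigma=\sigma_0+t/(w-y)$, where $x$ and $y$ are units. Suppose that there are $A,B\in\F$, with $AB$ transcendental, such that
\begin{align*}
    \rho_0(x+\zeta)&=y+A\zeta(1+o(1)),&\rho_0'(x+\zeta)&=A+o(1),\\
    \sigma_0(y+\omega)&=x+B\omega(1+o(1)),&\sigma_0'(y+\omega)&=B+o(1)
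\end{align*}
whenever $\zeta,\omega=o(1)$. Then the critical points of $\rho$ with residue $\bar x$, and those of $\sigma$ with residue $\bar y$, are wandering. Every cycle with residue $(\bar x,\bar y)$ has a transcendental multiplier.
\end{lemma}
\begin{proof}
Choose $r$ and $\alpha$ with $r^2=AB$ and $\alpha^2=t/A$, and put $\beta=A\alpha/r$, so that $\beta^2=t/B$. In the coordinates $\zeta/\alpha$ and $\omega/\beta$, both maps reduce on the units to $s\mapsto r(s+1/s)$, and the critical points in question reduce to $s=\pm1$. The iterates of $\pm1$ are rational functions of $r$ over $\Q$, and at $r=1$ their absolute values increase strictly. As $r$ is transcendental, the iterates are therefore distinct, finite and nonzero. The critical orbits are thus infinite, and keep the residues $\bar x$ and $\bar y$.

A cycle $(x+\zeta,y+\omega)$ with $\zeta,\omega=o(1)$ satisfies
\[
    \zeta\omega=A\zeta^2(1+o(1))+t=B\omega^2(1+o(1))+t .
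\]
Hence $A\zeta/\omega$ and $B\omega/\zeta$ reduce to the same square root $r$ of $AB$, and $t/(\zeta\omega)$ reduces to $1-r$. Both $(\zeta/\omega)\rho'$ and $(\omega/\zeta)\sigma'$ then reduce to $2r-1$, so the multiplier reduces to $(2r-1)^2$.
\end{proof}

\begin{proposition}[One limiting solution]\label{prop:one}
The solutions in Propositions~\ref{prop:half} and~\ref{prop:origin} are tame, and so are the regular and pinning solutions in Proposition~\ref{prop:weak}.
\end{proposition}
\begin{proof}
The functions $\rho_0$ and $\sigma_0$ have good reduction, and reduce to the vortex map $\bar f$ of a tame solution. Let $x$ and $y$ be the weak poles of $\rho$ and $\sigma$, when these exist. Up to mirror images, there are five cases:
\begin{enumerate}[(a)]
    \item A regular solution. The limit is free, and $(\bar x,\bar y)$ is a cycle.
    \item A pinning solution. The limit is pinned at $l$, and $(\bar x,\bar y)=(\infty,0)$.
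    \item Proposition~\ref{prop:half}. The limit is anchored, $\rho_0(x)=0$ and $\sigma=\sigma_0$.
    \item Proposition~\ref{prop:origin} with a free limit. Here $y=0$, and either $\rho=\rho_0$ or $\rho_0(x)=0$.
    \item The same as (d), but with a limit that is pinned at $l$.
\end{enumerate}
Every hole is a point of a cycle of $\bar f$, a zero of $\bar\rho$, or $0_w$. By Lemma~\ref{lem:tame}, the set $\cO(\bar f)$ contains no holes. Lemma~\ref{lem:hole} therefore shows that every point with residue in $\cO(\bar f)$ is wandering. In (b), (c) and (e) we let $\kappa$ denote the multiplier of the cycle $(\infty,0)$ of $\bar f$. It is transcendental, and equals $\gamma_J/\gamma_l$ in (b) and (e).

\emph{Special points.} A critical point of $f$ whose residue is not a hole reduces to a critical point of $\bar f$, and so its image is wandering. The same argument applies to $0_z$, which is never a hole, and to $0_w$ in (a). We are left with the critical points that reduce to a hole, and with $0_w$ in (b). In (a), the critical points are covered by Lemma~\ref{lem:local}.

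In (b) we use the coordinates $(Z,W)=(tz,w/t)$, and put $(\xi,\eta,u)=(tx,y/t,w_l/t)$. The weak poles still have residue $t$ in these coordinates, and $\rho_0$ and $\sigma_0$ reduce on the units to
\begin{equation}\label{eq:mobius}
    Z\mapsto\frac{\gamma_J}{Z},\qquad W\mapsto\frac{\gamma_l}{W-\bar u}.
\end{equation}
Lemma~\ref{lem:local} applies at $(\xi,\eta)$, with $AB=\kappa$. Away from these two residues, we have for $\abs z>1$ and $\abs w<1$ that
\begin{equation}\label{eq:outside}
\begin{aligned}
    \rho(z)&=\frac{\gamma_J+o(1)}{z},&\rho'(z)&=-\frac{\gamma_J+o(1)}{z^2},\\
    \sigma(w)&=\frac{\gamma_l+o(1)}{w-w_l},&\sigma'(w)&=-\frac{\gamma_l+o(1)}{(w-w_l)^2},
\end{aligned}
\end{equation}
so no other critical points reduce to the holes. The composition of the maps in \eqref{eq:mobius} is $W\mapsto\kappa(W-\bar u)$. Its fixed point $W_*$ is nonzero, and the orbit of $0$ is
\begin{equation}\label{eq:affine}
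    W_k=W_*(1-\kappa^k).
\end{equation}
These points are distinct. They differ from $W_*=\bar\eta$, and they differ from $\bar u$ because $W_{k+1}\neq0$. The orbit of $0_w$ under $f$ therefore reduces to this orbit, and $f(0_w)$ is wandering.

In (c), (d) and (e), consider a critical point $x+\zeta$ of $\rho$ with $\zeta=o(1)$. Then $t/\zeta^2=A+o(1)$, where $A\coloneqq\bar\rho'(\bar x)\neq0$, and the critical value is $2A\zeta(1+o(1))\asymp t^{1/2}$. In (d), its image reduces to $\bar\sigma(0)\in\cO(\bar f)$. In (c) and (e), we have $\rho(\sigma(w))=\kappa w(1+o(1))$ for $\abs t<\abs w<1$. In all three cases the critical value is wandering.

Finally, let $w=o(1)$ be a critical point of $\sigma$ in (d) or (e). In (d) we have $t/w^2=O(1)$, so $\sigma(w)$ reduces to $\bar\sigma(0)\in\cO(\bar f)$. In (e) we have
\[
    \frac{\gamma_l}{(w-w_l)^2}+\frac{t}{w^2}=O(1),\qquad w_l\asymp t,
\]
which forces $w\asymp t^{3/2}$. Thus $t\sigma(w)=-\gamma_l/\bar u+o(1)$, where again $u=w_l/t$. In the coordinates $(Z,W)$ the orbit then follows \eqref{eq:mobius} and \eqref{eq:affine}, and never returns to the weak pole at $W=0$. This proves (T3).

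\emph{Cycles.} Let $(z,w)$ be a cycle of $f$. If neither residue is a hole, the multiplier reduces to that of a cycle of $\bar f$.

Suppose that exactly one residue is a hole. The other residue is mapped to this hole by $\bar f$, so it is not critical, and the derivative there is a unit. If there is a jump, the multiplier has absolute value greater than $1$ by Lemma~\ref{lem:hole}. If there is none, then $(\bar z,\bar w)$ is a cycle of $\bar f$ with exactly one hole. This only happens in (e), with $(\bar z,\bar w)=(\infty,0)$. If $w=0$, the multiplier is then $\asymp1/t$. If $w\neq0$, put $\theta=w/(w-w_l)$. We have
\begin{align*}
    zw&=\gamma_J+o(1)=\gamma_l\theta+o(1),\\
    z^2\rho'(z)&=-\gamma_J+o(1),\qquad w^2\sigma'(w)=-\gamma_l\theta^2+o(1),
\end{align*}
so the multiplier reduces to $\kappa$.

Suppose now that both residues are holes. Case (a) is Lemma~\ref{lem:local}. In (b), it follows from \eqref{eq:outside} that $\bar Z=\bar\xi$ if and only if $\bar W=\bar\eta$. Either Lemma~\ref{lem:local} applies, or the multiplier reduces to $\kappa$ by \eqref{eq:outside}. In (d) and (e) we have $\bar\sigma(0)\neq\bar x$: In (d) the point $0_w$ is not on a cycle of $\bar f$, and in (e) it is a pole. Thus $\sigma$ jumps at $w$, which requires $w=O(t)$. With $\zeta=z-x$, this means that
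\[
    A\zeta(1+o(1))+t/\zeta=O(t).
\]
The product of the two terms is $\asymp t$, so they must cancel to leading order. Hence $\rho'(z)=2A+o(1)$ is a unit, and the multiplier has absolute value greater than $1$. This proves (T2).
\end{proof}

\begin{proposition}[Two limiting solutions]\label{prop:two}
The splitting solutions in Proposition~\ref{prop:weak} are tame.
\end{proposition}
\begin{proof}
Let $f_U=(\rho_U,\sigma_U)$ and $f_V=(\rho_V,\sigma_V)$ be the vortex maps of the two limiting solutions. The point $0_w$ is special for $f_U$, and $0_z$ is special for $f_V$. At finite residues other than poles, $f$ and its derivative reduce to those of $f_U$ in the coordinates $(z,w)$, and to those of $f_V$ in the coordinates $(z/t,tw)$. Points that reduce into $\cO(f_U)$ or $\cO(f_V)$ are therefore wandering. In particular, $f(0_w)$ and $f(0_z)$ are. The substitution $(z,w)\mapsto(tw,z/t)$ exchanges the roles of the two limits, and we will use this symmetry freely.

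In the intermediate region, where $\abs t<\abs z<1$ and $1<\abs w<1/\abs t$, we have
\[
    \rho(z)=\frac{\gamma_{Q\cup M}+o(1)}{z},\qquad\sigma(w)=\frac{\gamma_{P\cup M}+o(1)}{w},
\]
and corresponding formulas for the derivatives. The ratio of the two constants is transcendental. Hence this region is invariant, contains no critical points, and consists of wandering points.

We claim that if $z-z_j=o(1)$ and $z$ is not a pole, then
\begin{equation}\label{eq:dichotomy}
    \abs{\rho'(z)}\geq\abs{z-z_j}^{-2}\qquad\text{or}\qquad\rho(z)\text{ is wandering}.
\end{equation}
Put $\zeta=z-x$, $\alpha=\gamma_j/(z-z_j)^2$ and $\beta=t/\zeta^2$, so that $\rho'(z)=-\alpha-\beta+O(1)$. If the inequality fails, then $\beta=-\alpha(1+o(1))$. Since $x-z_j\asymp t$, this gives $z-z_j\asymp t$ and $\zeta\asymp t^{3/2}$. Consequently,
\[
    \rho(z)-y=\rho_0(z)-\rho_0(x)+t/\zeta=-2\alpha\zeta(1+o(1))\asymp t^{-1/2}.
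\]
The point $\rho(z)$ is then at distance $\abs t^{-1/2}$ from $w_l$ and $y$, and at distance $1/\abs t$ from the other poles of $\sigma$. Thus $\sigma(\rho(z))\asymp t^{1/2}$ lies in the intermediate region, which proves the claim.

Now let $z$ be a critical point of $\rho$. It is not intermediate, and $\abs z>1$ is impossible since then $z^2\rho'(z)=-\gamma_J+o(1)$. If $z=O(t)$, then $z/t$ reduces to a critical point of $\rho_V$. If $z$ is a unit, then either it reduces to a critical point of $\rho_U$, or $\bar z=\bar z_j$ and \eqref{eq:dichotomy} applies. In each case $\rho(z)$ is wandering, and (T3) follows by symmetry.

Let $(z,w)$ be a cycle. It avoids the intermediate region, and the second alternative in \eqref{eq:dichotomy} cannot occur. If $\abs z>1$, then $\bar w=0$ would be a pole of $\sigma_U$, contrary to Lemma~\ref{lem:tame}. By symmetry, $w=O(1/t)$. Four cases remain.
\begin{itemize}
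    \item $z\asymp1$ and $w=O(1)$. If $\bar z\neq\bar z_j$, the cycle reduces to a cycle of $f_U$, along with its multiplier. If $\bar z=\bar z_j$, then $\abs{\rho'(z)}>1$ by \eqref{eq:dichotomy}. Moreover, $\sigma'(w)$ is a unit, because $\sigma_U(\bar w)$ is a pole of $\rho_U$ and so is not a critical value.
    \item $z=O(t)$ and $w\asymp1/t$. This is symmetric to the first case.
    \item $z=O(t)$ and $w=O(1)$. Then $z/t$ and $w$ reduce to finite zeros of $\rho_V$ and $\sigma_U$. These are simple, so $\rho'(z)\asymp t^{-2}$ and $\sigma'(w)\asymp1$.
    \item $z\asymp1$ and $w\asymp1/t$. As $\rho(z)\asymp1/t$, we must have $z-z_i=O(t)$ for some $i\in P$. Hence $\abs{\rho'(z)}\geq\abs t^{-2}$, directly if $i\neq j$ and by \eqref{eq:dichotomy} if $i=j$. The symmetric statement is $\abs{\sigma'(w)}\geq1$.
\end{itemize}
In every case the multiplier either has a transcendental residue or has absolute value greater than $1$, which proves (T2).
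\end{proof}

\section{Any number of point vortices}\label{sec:main}

Define integers $\cN_m$, $\cP_m$ and $\cA_{m,r}$, for $m\geq2$ and $r\geq0$, by $\cN_2=1$, $\cP_2=0$ and
\begin{equation}\label{eq:recursion}
\begin{aligned}
    \cA_{m,r}&=\frac{(m+r-2)!}{(m-2)!}(\cN_m+m\cP_m),\\
    \cP_{m+1}&=(m-1)(\cN_m+m\cP_m),\\
    \cN_{m+1}&=(m^2+1)\cN_m+2m\cP_m+\sum_{\substack{p+q+r=m\\p,q\geq2,\ r\geq0}}\frac{m!\,\cA_{p,r}\cA_{q,r}}{(p-1)!\,(q-1)!\,r!}.
\end{aligned}
\end{equation}
The first values are as follows.
\[
\begin{array}{c|rrrrrr}
    m&2&3&4&5&6&7\\\hline
    \cP_m&0&1&16&360&11616&515400\\
    \cN_m&1&5&56&1104&33384&1427880
\end{array}
\]
All the ingredients of the main result are now in place.

\begin{theorem}[Generic nondegeneracy]\label{thm:main}
For every $N\geq2$ there is a nonzero polynomial $\Delta_N\in\Z[\gamma_1,\ldots,\gamma_N]$ with the following property. If $\gamma\in\C^N$ and $\Delta_N(\gamma)\neq0$, then \eqref{eq:free} has exactly $\cN_N$ complex solutions modulo scaling, and all of them are nondegenerate.
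\end{theorem}
\begin{proof}
We prove the following by induction on $m$: The generic free problem on $m$ vortices, the generic pinned problem on $m$ vortices, and the generic anchored problem with $m$ full and $r$ half vortices are tame, and they have $\cN_m$, $\cP_m$ and $\cA_{m,r}$ solutions, respectively.

For $m=2$, the free problem is covered by Lemma~\ref{lem:two}, and the pinned problem has no solutions. Suppose that the statement holds for the free and pinned problems on $m$ vortices, and for the anchored problems with fewer than $m$ full vortices.

By Propositions~\ref{prop:origin} and~\ref{prop:one}, the anchored problem with $m$ full vortices and no half vortices is tame, and has $\cN_m+m\cP_m$ solutions. We add the half vortices one at a time, using Propositions~\ref{prop:half} and~\ref{prop:one}. By Lemma~\ref{lem:tame} there are $m+r-2$ choices for the $r$th of them, and this gives $\cA_{m,r}$. Propositions~\ref{prop:origin} and~\ref{prop:one} also show that the pinned problem on $m+1$ vortices is tame, with $\cP_{m+1}$ solutions.

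The free problem on $m+1$ vortices is tame by Propositions~\ref{prop:weak}, \ref{prop:one} and~\ref{prop:two}. It has $(m^2+1)\cN_m$ regular solutions, by Lemma~\ref{lem:tame}, and $2m\cP_m$ pinning solutions. For the splitting solutions with $\abs P=p$, $\abs Q=q$ and $\abs M=r$, there are $m!/(p!\,q!\,r!)$ partitions and $pq$ choices of $(j,l)$. The total is $\cN_{m+1}$, which closes the induction.

Consider finally the set of $\gamma\in\C^N$ for which there are exactly $\cN_N$ solutions with $z_{12}=1$, all nondegenerate. By elimination of quantifiers, this set is constructible over $\Q$. We have shown that it contains every point with algebraically independent coordinates. It therefore contains the complement of a hypersurface defined over $\Q$.
\end{proof}

We may assume that $\Delta_N$ is divisible by each $\gamma_i$, and by $\gamma_J$ and $L_J$ for $J=\{1,\ldots,N\}$. For the physical problem we then obtain the following.

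\begin{corollary}[Real relative equilibria]\label{cor:real}
Let the strengths be real and nonzero.
\begin{enumerate}[(i)]
    \item If $\Delta_N(\gamma)\neq0$, then \eqref{eq:motion} has at most $\cN_N$ relative equilibria up to translations, rotations and dilations. All of them rotate, and all are nondegenerate.
    \item If, in addition, the strengths are positive, then $\sum_{i<k}\gamma_i\gamma_k\log\abs{q_i-q_k}$ is a Morse function on the quotient by rotations of
    \[
        S\coloneqq\Bigl\{q\in\C^N:\ q_i\neq q_k\text{ for }i\neq k,\ \sum\gamma_iq_i=0,\ \sum\gamma_i\abs{q_i}^2=1\Bigr\}.
    \]
    \item For any strengths, at most $\cN_N$ rotating relative equilibria are nondegenerate.
\end{enumerate}
Here $\abs{\cdot}$ denotes the usual absolute value on $\C$.
\end{corollary}
\begin{proof}
By \eqref{eq:motion} we have $\sum\gamma_i\dot q_i^{\,*}=0$ and $2\pi\iu\sum\gamma_iq_i\dot q_i^{\,*}=L_J$. When $\gamma_JL_J\neq0$, there are consequently no translating or stationary configurations. Dissimilar rotating configurations give solutions of \eqref{eq:free} that are not related by scaling. The real function
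\[
    E(q)\coloneqq\sum_{i<k}\gamma_i\gamma_k\log\abs{q_i-q_k}^2-2\pi\Omega\sum_i\gamma_i\abs{q_i}^2
\]
is, up to a constant, the restriction of $H_J$ to the real form $w=2\pi\Omega z^*$ of $\C^{2N}$. The two Hessians therefore have the same rank, which proves (i).

The critical points in (ii) are the relative equilibria in $S$, and the Hessian on $S$ is half the restriction of the Hessian of $E$. The translations and the radial direction span a complement to the tangent space of $S$. By translation invariance and homogeneity, this complement is orthogonal to the tangent space with respect to the Hessian of $E$. A null vector of the Hessian on $S$ is thus a null vector of the full Hessian, and so is tangent to the rotations.

Lastly, nondegenerate solutions of \eqref{eq:free} persist when $\gamma$ is perturbed to a point where $\Delta_N\neq0$. This gives (iii).
\end{proof}

\begin{remark}
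The exceptional set cannot be dispensed with, in view of the degenerate examples in \cite{MS}. The value $\cN_4=56$ coincides with the upper bound in \cite{ONeil07}. Our proof does not give $\Delta_N$ explicitly, and it does not tell how many of the $\cN_N$ solutions can be physical. It also relies on the force being rational in $z$ and $w$, and we make no claim about Smale's question for the Newtonian potential.
\end{remark}

\appendix
\section{}\label{app:two}

This appendix supplies the first step of the induction.

\begin{lemma}[Two vortices]\label{lem:two}
The generic free problem on two vortices has exactly one solution, and it is tame.
\end{lemma}
\begin{proof}
With $\Gamma=\gamma_1+\gamma_2$ and $s=z_{12}w_{12}$, we have
\[
    H=\gamma_1\gamma_2\Bigl(\log s-\frac s\Gamma\Bigr)-\frac1\Gamma(\gamma_1z_1+\gamma_2z_2)(\gamma_1w_1+\gamma_2w_2).
\]
The only solution is thus $z=w=(\gamma_2,-\gamma_1)/\sqrt\Gamma$, and it is nondegenerate. Put $\varepsilon=(\gamma_2-\gamma_1)/\Gamma$, which is transcendental. In the coordinate $X=2z/\sqrt\Gamma-\varepsilon$, and the same coordinate for $w$, both $\rho$ and $\sigma$ become
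\[
    G(X)=\frac{4(X-\varepsilon)}{X^2-1}-\varepsilon,
\]
and the origins correspond to $X=-\varepsilon$.

The fixed points of $G$ are the roots of $\varepsilon(X^2+3)=X(5-X^2)$. They are transcendental, and $G'(X)=-12/(X^2+3)$ at each of them. In particular, there are three distinct ones. The remaining two fixed points of $G\circ G$ are $\pm\iu\sqrt3$, with multiplier $(1+3\varepsilon^2)/4$. This proves (T2).

For (T3) we work over Puiseux series in $\varepsilon$. The map $G$ reduces to $4X/(X^2-1)$ without loss of degree, and its critical points reduce to $\pm\iu$. The reduced orbits of these points consist of the numbers $\pm\iu Y_k$, where $Y_0=1$ and $Y_{k+1}=4Y_k/(Y_k^2+1)$. This recursion is a contraction of the real interval $[1,2]$, with fixed point $\sqrt3$. The $Y_k$ are rational, so they take infinitely many values, and none of them is zero. Hence the critical values of $G$ are wandering.

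In the coordinate $T=X/\varepsilon$, the map $G$ reduces to $T\mapsto3-4T$. The orbit of $T=-1$ is $(3-8(-4)^k)/5$, which is infinite and does not return to $-1$. The images of the origins are therefore wandering as well.
\end{proof}

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}
\begin{thebibliography}{99}

\bibitem{AK} A. Albouy and V. Kaloshin, \emph{Finiteness of central configurations of five bodies in the plane}, Ann. of Math. (2) \textbf{176} (2012), 535--588.

\bibitem{Aref} H. Aref, P. K. Newton, M. A. Stremler, T. Tokieda, and D. L. Vainchtein, \emph{Vortex crystals}, Adv. Appl. Mech. \textbf{39} (2003), 1--79.

\bibitem{Benedetto} R. L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Graduate Studies in Mathematics, vol. 198, American Mathematical Society, 2019.

\bibitem{CWW} R. M. Chen, S. Walsh, and M. H. Wheeler, \emph{Desingularization and global continuation for hollow vortices}, preprint, 2023.

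\bibitem{HM} M. Hampton and R. Moeckel, \emph{Finiteness of stationary configurations of the four-vortex problem}, Trans. Amer. Math. Soc. \textbf{361} (2009), 1317--1332.

\bibitem{HW} Z. Hassainia and M. H. Wheeler, \emph{Multipole vortex patch equilibria for active scalar equations}, SIAM J. Math. Anal. \textbf{54} (2022), 6054--6095.

\bibitem{JL} A. Jensen and A. Leykin, \emph{Smale's 6th problem for generic masses}, J. Exp. Math. \textbf{1} (2025), 306--314.

\bibitem{KN} D. Khavinson and G. Neumann, \emph{On the number of zeros of certain rational harmonic functions}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1077--1085.

\bibitem{MS} K. R. Meyer and D. S. Schmidt, \emph{Bifurcations of relative equilibria in the $N$-body and Kirchhoff problems}, SIAM J. Math. Anal. \textbf{19} (1988), 1295--1313.

\bibitem{Moeckel} R. Moeckel, \emph{Relative equilibria of the four-body problem}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 417--435.

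\bibitem{ONeil87} K. A. O'Neil, \emph{Stationary configurations of point vortices}, Trans. Amer. Math. Soc. \textbf{302} (1987), 383--425.

\bibitem{ONeil07} \bysame, \emph{Relative equilibrium and collapse configurations of four point vortices}, Regul. Chaotic Dyn. \textbf{12} (2007), 117--126.

\bibitem{Palmore} J. I. Palmore, \emph{Relative equilibria of vortices in two dimensions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{79} (1982), 716--718.

\bibitem{Roberts} G. E. Roberts, \emph{Morse theory and relative equilibria in the planar $n$-vortex problem}, Arch. Ration. Mech. Anal. \textbf{228} (2018), 209--236.

\bibitem{SLL} O. S\`ete, R. Luce, and J. Liesen, \emph{Perturbing rational harmonic functions by poles}, Comput. Methods Funct. Theory \textbf{15} (2015), 9--35.

\bibitem{Smale} S. Smale, \emph{Problems on the nature of relative equilibria in celestial mechanics}, Manifolds--Amsterdam 1970, Lecture Notes in Mathematics, vol. 197, Springer, 1971, pp. 194--198.

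\bibitem{Varholm} K. Varholm, \emph{Solitary gravity-capillary water waves with point vortices}, Discrete Contin. Dyn. Syst. \textbf{36} (2016), 3927--3959.

\bibitem{Xia} Z. Xia, \emph{Central configurations with many small masses}, J. Differential Equations \textbf{91} (1991), 168--179.

\bibitem{Yu} X. Yu, \emph{Finiteness of stationary configurations of the planar four-vortex problem}, Adv. Math. \textbf{435} (2023).

\bibitem{YZ} X. Yu and S. Zhu, \emph{On finiteness of stationary configurations of the planar five-vortex problem}, preprint.

\end{thebibliography}

\end{document}
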